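\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{setting}[theorem]{Setting}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{step}{Step}

\numberwithin{equation}{theorem}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}

\newcommand{\sA}{\mathscr{A}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sU}{\mathscr{U}}
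\newcommand{\sV}{\mathscr{V}}
\newcommand{\sEnd}{\mathscr{E}\!\mathit{nd}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}

\title{Boundedness of Fano bundles of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Fano bundle on an $n$-fold is the direct sum of copies of one line bundle and a bundle whose rank is bounded in terms of $n$.
Hence, for fixed $n$, the Fano manifolds of large dimension which are projective bundles over $n$-folds all come from one bounded family by adding trivial summands.
\end{abstract}

\maketitle

\section*{Introduction}

A vector bundle $\sE$ on a complex projective manifold $X$ is a \emph{Fano bundle} if its projectivization $\bP(\sE)$ is a Fano manifold.
The notion is due to Szurek and Wi\'sniewski, who showed that the base $X$ is then Fano as well \cite{SW90a}.
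Such bundles are a basic source of Fano manifolds with Picard number at least two.

If both $n=\dim X$ and $r=\rank\sE$ are fixed, then the manifolds $\bP(\sE)$ form finitely many families \cite{KMM92}.
The rank, however, is not bounded in terms of $n$.
Indeed, if $\sE_0$ is a nef bundle and $-K_X-c_1(\sE_0)$ is ample, then every member of the \emph{series}
\[
\sE_0,\quad \sE_0\oplus\cO,\quad \sE_0\oplus\cO^{\oplus2},\quad\dots
\]
is a Fano bundle.
This leads to a finiteness problem.
Do finitely many families of series account for all Fano bundles of large rank, up to twist?
In particular, do the indecomposable Fano bundles on a given $X$ have bounded rank?
For the projective plane, the answer can be read off from an explicit list:

\begin{theorem}[\cite{SW90b}]\label{thm:P2}
Up to twist, a Fano bundle of rank $r$ on $\bP^2$ is either a nef direct sum of line bundles with $c_1\leq2$, or the cokernel of a bundle injection of one of the following types:
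\[
\begin{aligned}
\cO(-1)&\to\cO^{\oplus r+1}, & \cO(-1)&\to\cO(1)\oplus\cO^{\oplus r},\\
\cO(-1)^{\oplus2}&\to\cO^{\oplus r+2},\qquad & \cO(-2)&\to\cO^{\oplus r+1}.
\end{aligned}
\]
\end{theorem}

Each bundle in this list is the sum of a trivial bundle and a bundle of rank at most five.

In higher dimension, the known classifications restrict either the rank or the positivity of $\sE$.
Fano bundles of rank two are classified on projective spaces and quadrics \cite{SW90a,APW94}, and on Fano manifolds with $H^2(X,\mathbb Z)\simeq H^4(X,\mathbb Z)\simeq\mathbb Z$ \cite{MOS14}.
In arbitrary rank, nef bundles are classified on $\bP^n$ for $c_1\leq3$ and on quadrics for $c_1\leq1$ \cite{PSW92a,Ohn16}; see also \cite{Sie09} for a rank-independent bound on globally generated bundles.
But the Fano condition does not visibly provide a nef twist with small determinant.
We know of no published answer to the finiteness problem for any base of dimension at least three.

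In this paper we solve the problem for all bases.
Since a Fano manifold may have a nontrivial Brauer group \cite{OR24}, we allow any \emph{smooth $\bP^{r-1}$-fibration}, that is, any smooth projective morphism with fibers $\bP^{r-1}$.

\begin{theorem}\label{thm:main}
For each $n\geq1$ there is a positive integer $C(n)$ with the following properties.
\begin{enumerate}
\item Every Fano bundle on an $n$-fold is of the form $\sE_0\oplus\sL^{\oplus k}$, where $\sL$ is a line bundle, $k\geq0$ and $\rank\sE_0\leq C(n)$.
\item Let $\pi\colon Y\to X$ be a smooth $\bP^{r-1}$-fibration over a projective $n$-fold, with $r\geq N(n)\coloneqq C(n)+n+1$.
Then $Y$ is Fano if and only if
\[
Y\simeq\bP(\sE_0\oplus\cO_X^{\oplus k})
\]
over $X$, where $\sE_0$ is nef, $\rank\sE_0\leq C(n)$ and $-K_X-c_1(\sE_0)$ is ample.
\end{enumerate}
\end{theorem}

Thus an indecomposable Fano bundle on an $n$-fold has rank at most $C(n)$.
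On projective space the bounds are explicit:

\begin{theorem}\label{thm:Pn}
Let $\sE$ be a Fano bundle on $\bP^n$ of rank at least $8\binom{2n}{n}$.
Then a twist of $\sE$ is isomorphic to $\sE_0\oplus\cO^{\oplus k}$, where $\sE_0$ is nef, $c_1(\sE_0)\leq n$ and
\[
\rank\sE_0\leq\binom{2n}{n}-1.
\]
For every $n$, equality is attained by an indecomposable bundle $\sE_0$.
\end{theorem}

\begin{remark}
By Theorem~\ref{thm:Pn}, the largest rank of an indecomposable Fano bundle on $\bP^n$ lies between $\binom{2n}{n}-1$ and $8\binom{2n}{n}$, so it has order $4^n/\sqrt n$.
We do not determine its exact value, and we do not list the bundles $\sE_0$ or the Fano bundles of small rank.
For a general base, our constant $C(n)$ depends on the boundedness of Fano $n$-folds and is not made explicit.
\end{remark}

\subsection{}
Theorem~\ref{thm:main} gives boundedness statements for Fano manifolds whose dimension is not fixed in advance.
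The first one is the finiteness of the series:

\begin{corollary}\label{cor:family}
For each $n$ there are a scheme $T$ of finite type, a smooth family $\cX\to T$ of Fano $n$-folds and a vector bundle $\sU$ of rank $N(n)$ on $\cX$ with the following property.
For every $r\geq N(n)$, the Fano manifolds with a smooth $\bP^{r-1}$-fibration over an $n$-fold are exactly the manifolds
\[
\bP_{\cX_t}\bigl(\sU_t\oplus\cO^{\oplus r-N(n)}\bigr),\qquad t\in T(\bC).
\]
In particular, the number of their deformation types is bounded independently of $r$.
\end{corollary}

The second one shows that K\"ahler--Einstein metrics eventually occur only on products:

\begin{corollary}\label{cor:Kss}
Let $Y$ be a K-semistable Fano manifold with a smooth $\bP^{r-1}$-fibration over an $n$-fold $X$.
If $r\geq N(n)$, then $Y\simeq X\times\bP^{r-1}$.
Hence, for fixed $n$ and arbitrary $r$, the remaining manifolds $Y$ form a bounded family.
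\end{corollary}

\subsection{}
The proof is organized as follows.
We work with the sheaf of algebras $\sA=\sEnd(\sE)$, so that no twist of $\sE$ has to be chosen.
The Fano condition says that a $\bQ$-twist of $\sE$ is ample with first Chern class $-K_X$.
Therefore the invariants of $\sA$ should differ from those of $\cO^{\oplus r^2}$ by terms which are only linear in $r$.
Section~\ref{sect:pre} collects the tools needed to make this precise.

In Section~\ref{sect:split} we prove the splitting.
There are three ingredients:
\begin{enumerate}
\item Nakano vanishing and Riemann--Roch give $h^0(\sA)\geq r^2-O(r)$.
\item Restriction to a curve shows that $H^0(\sA)$ loses only $O(r)$ dimensions when it is evaluated at a general point.
\item A subalgebra of $M_r(\bC)$ of codimension $O(r)$ contains a matrix block of size $r-O(1)$.
\end{enumerate}

In Section~\ref{sect:comp} we show that $n+1$ trivial summands force a Fano bundle to be nef, which finishes the proof of Theorem~\ref{thm:main}.
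Section~\ref{sect:Pn} treats $X\simeq\bP^n$, and the corollaries are proved in Section~\ref{sect:app}.

\begin{notation}
The ground field is $\bC$, and an $n$-fold is smooth and connected.
\begin{enumerate}
\item $\bP(\sE)$ is the bundle of one-dimensional quotients of $\sE$, $\pi$ is its projection and $\xi$ is its tautological divisor. Thus
\[
-K_{\bP(\sE)}=r\xi+\pi^*(-K_X-c_1(\sE)).
\]
\item For a $\bQ$-divisor class $\delta$, the $\bQ$-twisted bundle $\sE\langle\delta\rangle$ is nef (resp.\ ample) if $\xi+\pi^*\delta$ is so. Its Chern character is $\ch(\sE)e^\delta$.
\item $p_d(\sF)\coloneqq d!\,\ch_d(\sF)$ is the $d$-th power sum of the Chern roots of $\sF$, and $s_\lambda(\sF)$ is the Schur function of the Chern roots.
\item The zero bundle is regarded as nef.
\end{enumerate}
\end{notation}

\section{Preliminaries}\label{sect:pre}

Here we recall the algebra attached to a smooth $\bP^{r-1}$-fibration, and prepare estimates for Chern numbers and for numbers of sections.

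\subsection{Smooth $\bP^{r-1}$-fibrations}\label{sect:BS}

Let $\pi\colon Y\to X$ be a smooth $\bP^{r-1}$-fibration over a projective manifold.
It is trivial locally in the \'etale topology.
The same $\mathrm{PGL}_r$-cocycle defines a sheaf $\sA$ of Azumaya algebras with fibers $M_r(\bC)$, normalized so that $\sA=\sEnd(\sE)$ when $Y=\bP(\sE)$.
We use the following standard facts (see \cite{Art82}):
\begin{itemize}
\item $\sA\simeq\cO_X\oplus\pi_*T_\pi$, and $R^i\pi_*T_\pi=0$ for $i>0$.
\item If $f\colon Z\to X$ lifts to $Y$, then $Y\times_XZ\simeq\bP(\sV)$ and $f^*\sA\simeq\sEnd(\sV)$ for a vector bundle $\sV$ on $Z$. By Tsen's theorem, this applies whenever $Z$ is a smooth curve.
\item If $e\in H^0(\sA)$ is an idempotent of rank one at every point, then $\sE\coloneqq\sA e$ is a vector bundle with $\sA\simeq\sEnd(\sE)$ and $Y\simeq\bP(\sE)$.
\end{itemize}
If $Y$ is Fano, then so is $X$ \cite[Corollary~2.9]{KMM92}.

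\begin{lemma}\label{lem:twist}
Assume that $Y$ is Fano.
Let $f\colon Z\to X$ be a morphism from a projective variety with $Y\times_XZ\simeq\bP(\sV)$.
Then $\sV$ has a nef $\bQ$-twist $\sF$ with $c_1(\sF)=f^*(-K_X)$.
If $f$ is finite, then $\sF$ is ample.
\end{lemma}

\begin{proof}
Set $\delta\coloneqq(f^*(-K_X)-c_1(\sV))/r$ and $\sF\coloneqq\sV\langle\delta\rangle$.
The pullback of $-K_Y$ to $\bP(\sV)$ is $r(\xi+\pi^*\delta)$.
\end{proof}

\subsection{Chern numbers of nef bundles}

The point of the next estimate is that the rank does not appear in it.

\begin{lemma}\label{lem:chern}
Let $\sF$ be a nef $\bQ$-twisted bundle on a projective variety $Z$ of dimension $d$.
For every partition $\mu=(\mu_1,\dots,\mu_l)$ of $d$ into positive integers,
\[
\left|\int_Zp_{\mu_1}(\sF)\cdots p_{\mu_l}(\sF)\right|\leq\int_Zc_1(\sF)^d.
\]
\end{lemma}

\begin{proof}
By the theorem of Fulton and Lazarsfeld, $\int_Zs_\lambda(\sF)\geq0$ for every partition $\lambda$ of $d$ \cite{FL83}, \cite[Theorem~8.3.9]{Laz04}.
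(The $\bQ$-twisted case follows by passing to a finite cover on which the twist becomes integral.)
Let $\chi^\lambda$ be the irreducible characters of the symmetric group on $d$ letters.
The Frobenius formula gives
\[
p_{\mu_1}\cdots p_{\mu_l}=\sum_\lambda\chi^\lambda(\mu)s_\lambda,
\qquad
c_1^d=\sum_\lambda\chi^\lambda(1)s_\lambda.
\]
It remains to note that $|\chi^\lambda(\mu)|\leq\chi^\lambda(1)$.
\end{proof}

\subsection{Constants depending on $n$}

\begin{lemma}\label{lem:constants}
There are positive integers $m$, $v$, $h$ and $\tau$, depending only on $n$, such that the following hold for every Fano $n$-fold $X$:
\begin{enumerate}
\item $A\coloneqq-mK_X$ is very ample, $A^n\leq v$ and $h^1(T_X)\leq h$.
\item For $1\leq d\leq n$ one can write $\td_{n-d}(X)=\sum_iq_{d,i}[Z_{d,i}]$, where $q_{d,i}\in\bQ$ and the $Z_{d,i}$ are subvarieties of dimension $d$, so that
\[
\sum_{d,i}|q_{d,i}|\,(-K_X)^d\cdot Z_{d,i}\leq\tau.
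\]
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) holds because Fano $n$-folds form a bounded family \cite{KMM92}.

The bundle $\Omega_X(2A)$ is globally generated, with first Chern class $(2n-1/m)A$.
The class $\td_{n-d}(X)$ is a linear combination of the classes
\[
W_\lambda\coloneqq A^{n-d-|\lambda|}\,s_\lambda(\Omega_X(2A)),\qquad|\lambda|\leq n-d,
\]
with rational coefficients that depend only on $n$, $d$ and $\lambda$.
Each $W_\lambda$ is zero or is represented by an effective cycle, obtained by pulling back a general Schubert variety and cutting with general members of $|A|$.
The expansion of $c_1^{|\lambda|}$ in Schur classes has positive integer coefficients, so
\[
(-K_X)^d\cdot W_\lambda\leq A^d\cdot W_\lambda\leq A^{n-|\lambda|}c_1(\Omega_X(2A))^{|\lambda|}\leq(2n)^nv.
\]
This proves (2).
\end{proof}

\subsection{Counting sections on a curve}

\begin{lemma}\label{lem:curve}
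A nef bundle $\sV$ on a smooth projective curve satisfies $h^0(\sV)\leq\rank\sV+\deg\sV$.
\end{lemma}

\begin{proof}
Every quotient of $\sV$ has nonnegative degree.
Hence we may replace $\sV$ with the subsheaf generated by its global sections.
Then $\rank\sV$ general sections generate a trivial subsheaf, and the quotient has length $\deg\sV$.
\end{proof}

The following is the hyperplane section argument behind the Le Potier--Simpson estimate (cf.\ \cite[Section~3.3]{HL10}).

\begin{lemma}\label{lem:restriction}
Let $\sG$ be a subsheaf of a vector bundle $\sV$ on a projective $n$-fold, $A$ a very ample divisor and $\Gamma$ the intersection of $n-1$ general members of $|A|$.
Then $\sG|_\Gamma$ is a subsheaf of $\sV|_\Gamma$ of the same rank as $\sG$, and
\[
h^0(\sG)\leq\sum_{j_1,\dots,j_{n-1}\geq0}h^0\bigl(\sG|_\Gamma(-(j_1+\dots+j_{n-1})A)\bigr).
\]
\end{lemma}

\begin{proof}
For $n=1$ the sum has the single term $h^0(\sG)$.
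Let $n\geq2$.
A general $D\in|A|$ contains no associated point of $\sV/\sG$, so $\sG|_D\subset\sV|_D$.
We have exact sequences
\[
0\to\sG(-(j+1)A)\to\sG(-jA)\to\sG|_D(-jA)\to0,
\]
and $H^0(\sG(-jA))=0$ for $j\gg0$.
Thus $h^0(\sG)\leq\sum_{j\geq0}h^0(\sG|_D(-jA))$, and we conclude by induction on $n$.
\end{proof}

\section{Splitting theorem}\label{sect:split}

Throughout this section we work in the following situation:

\begin{setting}\label{set}
$Y$ is a Fano manifold, $\pi\colon Y\to X$ is a smooth $\bP^{r-1}$-fibration over an $n$-fold with $r\geq2$, and $\sA$ is the associated Azumaya algebra.
The subsheaf of $\sA$ generated by global sections is denoted by $\sG$, and $g\coloneqq\rank\sG$.
\end{setting}

With the constants of Lemma~\ref{lem:constants}, we set
\[
C(n)\coloneqq4\tau+2v+2h.
\]
Our goal is:

\begin{theorem}\label{thm:split}
In Setting~\ref{set}, assume $r>C(n)$.
Then $Y\simeq\bP(\sE_0\oplus\cO_X^{\oplus k})$ over $X$, for a vector bundle $\sE_0$ of rank at most $C(n)$.
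\end{theorem}

\subsection{Lower bound for $h^0(\sA)$}

\begin{lemma}\label{lem:vanishing}
$h^0(\sA)\geq\chi(\sA)-h^1(T_X)$.
\end{lemma}

\begin{proof}
Since $T_Y\simeq\Omega_Y^{\dim Y-1}(-K_Y)$, the Akizuki--Nakano theorem gives $H^i(T_Y)=0$ for $i\geq2$.
The same holds on $X$.
The relative tangent sequence yields exact sequences
\[
H^{i-1}(X,T_X)\to H^i(Y,T_\pi)\to H^i(Y,T_Y).
\]
For $i>0$ we have $H^i(\cO_X)=0$, and hence $H^i(X,\sA)\simeq H^i(Y,T_\pi)$.
Therefore $h^2(\sA)\leq h^1(T_X)$, and $H^i(\sA)=0$ for $i\geq3$.
\end{proof}

\begin{lemma}\label{lem:chA}
Let $Z\subset X$ be a subvariety of dimension $d\geq1$.
If $d$ is odd, then $\int_Z\ch_d(\sA)=0$.
If $d$ is even, then
\[
\left|\int_Z\ch_d(\sA)\right|\leq\frac{2r+2^d-2}{d!}\,(-K_X)^d\cdot Z.
\]
\end{lemma}

\begin{proof}
The trace form makes $\sA$ self-dual, which settles the odd case.

Let $d$ be even.
Choose a subvariety $Z'\subset Y$ which maps generically finitely onto $Z$, and let $f\colon Z'\to X$ be the projection.
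Then $f^*\sA\simeq\sEnd(\sV)$ for a vector bundle $\sV$.
Let $\sF=\sV\langle\delta\rangle$ be the nef twist of Lemma~\ref{lem:twist}.
Since $\ch(f^*\sA)=\ch(\sV)e^{\delta}\cdot\ch(\sV^*)e^{-\delta}$, we have
\[
d!\,\ch_d(f^*\sA)=2r\,p_d(\sF)+\sum_{a=1}^{d-1}(-1)^a\binom da p_a(\sF)\,p_{d-a}(\sF).
\]
Apply Lemma~\ref{lem:chern} to each term, and divide by the degree of $Z'\to Z$.
\end{proof}

\begin{proposition}\label{prop:lower}
$h^0(\sA)\geq r^2-2\tau r-h$.
\end{proposition}

\begin{proof}
As $\chi(\cO_X)=1$, the Riemann--Roch theorem reads
\begin{equation}\label{eq:RR}
\chi(\sA)=r^2+\sum_{d\geq1}\sum_iq_{d,i}\int_{Z_{d,i}}\ch_d(\sA).
\end{equation}
For $d\geq2$ we have $(2r+2^d-2)/d!\leq r+1\leq2r$.
Hence $\chi(\sA)\geq r^2-2\tau r$ by Lemmas~\ref{lem:constants} and \ref{lem:chA}.
Now apply Lemma~\ref{lem:vanishing}.
\end{proof}

\subsection{Upper bound for $h^0(\sA)$}

\begin{proposition}\label{prop:upper}
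$h^0(\sA)\leq g+vr$.
\end{proposition}

\begin{proof}
Let $A=-mK_X$, and let $\Gamma$ be as in Lemma~\ref{lem:restriction}.
Set $\gamma\coloneqq-K_X\cdot\Gamma$, so that $\gamma\leq A\cdot\Gamma\leq v$.
By Lemma~\ref{lem:twist}, $\sA|_\Gamma\simeq\sEnd(\sV)$, where $\sV$ has an ample $\bQ$-twist $\sF$ of degree $\gamma$.

List the Harder--Narasimhan slopes of $\sF$, each repeated according to the rank of its graded piece:
\[
\mu_1\geq\dots\geq\mu_r>0,\qquad\sum_i\mu_i=\gamma.
\]
In characteristic zero, tensor products of semistable bundles are semistable.
Hence the slopes of $\sA|_\Gamma$ are the numbers $\mu_i-\mu_j$.
This has two consequences:
\begin{itemize}
\item All slopes are smaller than $A\cdot\Gamma$, so $H^0(\sA|_\Gamma(-jA))=0$ for $j\geq1$.
\item Every subsheaf of $\sA|_\Gamma$ has degree at most $\sum_{i,j}\max(\mu_i-\mu_j,0)\leq r\gamma$.
\end{itemize}
The subsheaf $\sG|_\Gamma$ is globally generated of rank $g$.
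By Lemmas~\ref{lem:restriction} and \ref{lem:curve},
\[
h^0(\sA)=h^0(\sG)\leq h^0(\sG|_\Gamma)\leq g+r\gamma\leq g+vr.\qedhere
\]
\end{proof}

\subsection{Matrix blocks}

\begin{proposition}\label{prop:block}
There is an integer $k\geq0$ such that
\[
g\leq\frac{r(r+k)}2
\]
and, if $k>0$, then $Y\simeq\bP(\sE_0\oplus\cO_X^{\oplus k})$ over $X$ for a vector bundle $\sE_0$.
\end{proposition}

\begin{proof}
\setcounter{step}{0}
\begin{step}
By Wedderburn's principal theorem, the finite-dimensional algebra $R\coloneqq H^0(\sA)$ decomposes as
\[
R=\Bigl(\prod_iM_{k_i}(\bC)\Bigr)\oplus J,
\]
where the first summand is a subalgebra and $J$ is the radical.
For a general point $x\in X$, the image of $R$ in the fiber $\sA\otimes\bC(x)\simeq M_r(\bC)$ has dimension $g$.

Take a composition series of the $R$-module $\bC^r$.
Let $\rho_i\geq0$ be the multiplicity of the simple module $\bC^{k_i}$ belonging to the $i$-th factor.
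Then $\sum_i\rho_ik_i=r$.
Define $k$ to be the largest $k_i$ with $\rho_i=1$, and set $k\coloneqq0$ if there is no such index.

The radical annihilates every composition factor.
Thus its image consists of strictly block upper triangular matrices, and has dimension at most $(r^2-\sum_i\rho_ik_i^2)/2$.
The factors with $\rho_i=0$ act as zero.
Therefore
\[
g\leq\frac{r^2}2+\sum_{\rho_i\geq1}\Bigl(1-\frac{\rho_i}2\Bigr)k_i^2
\leq\frac{r^2}2+\frac12\sum_{\rho_i=1}k_i^2
\leq\frac{r^2+rk}2.
\]
\end{step}

\begin{step}
Assume $k>0$.
Let $e_{ab}\in R$ $(1\leq a,b\leq k)$ be the matrix units of a factor with $k_i=k$ and $\rho_i=1$.
The idempotents $e_{aa}$ have rank one at $x$.
Their traces are regular functions on $X$, hence constant, so they have rank one everywhere.

By Subsection~\ref{sect:BS}, $\sA\simeq\sEnd(\sE)$ and $Y\simeq\bP(\sE)$ for $\sE\coloneqq\sA e_{11}$.
The idempotents give a decomposition
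\[
\sE=\Bigl(1-\sum_ae_{aa}\Bigr)\sE\ \oplus\ \bigoplus_{a=1}^ke_{aa}\sE.
\]
The sections $e_{ab}$ identify the line bundles $e_{aa}\sE$ with one another.
Twisting by their common inverse gives the required form.\qedhere
\end{step}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $k$ be as in Proposition~\ref{prop:block}.
By Propositions~\ref{prop:lower} and \ref{prop:upper},
\[
r^2-2\tau r-h\leq h^0(\sA)\leq\frac{r(r+k)}2+vr.
\]
Hence $r-k\leq4\tau+2v+2h/r\leq C(n)$.
Since $r>C(n)$, we have $k>0$, and Proposition~\ref{prop:block} provides $\sE_0$ of rank $r-k$.
\end{proof}

\section{Nefness criterion}\label{sect:comp}

This section shows that the twist singled out by the trivial summands is nef, and then proves Theorem~\ref{thm:main}.
The next proposition plays the role of the comparison lemma of Peternell, Szurek and Wi\'sniewski \cite[(3.1)]{PSW92b}, which concerns ample bundles of rank $n-1$ with $c_1(\sE)=c_1(X)$.

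\begin{proposition}\label{prop:nef}
Let $\sE_0$ be a vector bundle on a projective $n$-fold $X$.
The following are equivalent:
\begin{enumerate}
\item $\sE_0$ is nef and $M\coloneqq-K_X-c_1(\sE_0)$ is ample.
\item $\sE_0\oplus\cO_X^{\oplus k}$ is a Fano bundle for every $k\geq0$ for which it is nonzero.
\item $\sE_0\oplus\cO_X^{\oplus k}$ is a Fano bundle for some $k\geq n+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $Y\coloneqq\bP(\sE_0\oplus\cO_X^{\oplus k})$, so that $-K_Y=r\xi+\pi^*M$.

(1) $\Rightarrow$ (2).
The divisor $\xi$ is nef, and $\xi+t\pi^*M$ is ample for $t\gg0$.
The class $-K_Y$ is a positive combination of these two, hence ample.

(2) $\Rightarrow$ (3) is trivial.

(3) $\Rightarrow$ (1).
A trivial quotient line bundle defines a section of $\pi$ on which $-K_Y$ restricts to $M$.
Thus $M$ is ample.

Suppose that $\xi$ is not nef.
By the cone theorem, $\xi$ is negative on an extremal ray of the Fano manifold $Y$.
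Let $\varphi$ be its contraction, $\ell\geq1$ its length and $F$ an irreducible component of a nontrivial fiber.
The inequality of Ionescu and Wi\'sniewski \cite[Theorem~0.4]{Ion86}, \cite[Theorem~1.1]{Wis91} states that
\[
\dim\Exc(\varphi)+\dim F\geq\dim Y+\ell-1.
\]
The trivial summands give $k$ sections of $\cO(\xi)$ whose common zero locus is $\bP(\sE_0)$.
Every curve contracted by $\varphi$ has negative $\xi$-degree, so it lies in this locus.
Hence $\Exc(\varphi)$ has codimension at least $k$, and $\dim F\geq k\geq n+1$.
But $\xi$ is positive on the curves contracted by $\pi$, so $F\to X$ is finite.
This is impossible.
\end{proof}

\begin{remark}
\hfill
\begin{enumerate}
\item The bound $k\geq n+1$ is sharp.
The bundle $\cO(-1)\oplus\cO^{\oplus n}$ on $\bP^n$ is not nef.
It is Fano, because $-K_Y=(n+1)(\xi+\pi^*H)+\pi^*H$, where $H$ is a hyperplane.
\item If $\sE_0$ is nef and $k\geq1$, then $\Nef(Y)=\bR_{\geq0}\,\xi+\pi^*\Nef(X)$.
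This is seen by restricting a divisor to a fiber and to the section used above.
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Let $\sE$ be a Fano bundle of rank $r$.
If $r\leq C(n)$, take $k=0$.
Otherwise apply Theorem~\ref{thm:split}, noting that $\bP(\sE)\to X$ determines $\sE$ up to twist.

(2) If $Y$ is Fano, then Theorem~\ref{thm:split} gives $Y\simeq\bP(\sE_0\oplus\cO_X^{\oplus k})$ with $k\geq r-C(n)\geq n+1$.
The positivity of $\sE_0$ and $-K_X-c_1(\sE_0)$, as well as the converse, follows from Proposition~\ref{prop:nef}.
\end{proof}

\section{Case $X\simeq\bP^n$}\label{sect:Pn}

We now prove Theorem~\ref{thm:Pn}.
Chern classes are identified with integers, and we set
\[
P(x)\coloneqq\binom{x+n}n=\prod_{i=1}^n\Bigl(1+\frac xi\Bigr),\qquad b\coloneqq P(n)=\binom{2n}n.
\]
Write $\td_{n-d}(\bP^n)=q_d[\bP^d]$.
Riemann--Roch gives $P(x)=\sum_dq_dx^d/d!$, so every $q_d$ is positive.

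\subsection{Effective splitting}

\begin{proposition}\label{prop:Pnnef}
A Fano bundle $\sE$ of rank $r\geq8b$ on $\bP^n$ has a nef twist with $c_1\leq n$.
\end{proposition}

\begin{proof}
We use Setting~\ref{set} for $Y=\bP(\sE)$, and sharpen both bounds for $h^0(\sA)$.

\setcounter{step}{0}
\begin{step}
We have $P(n+1)<2b$ and $|P(-n-1)|=1$.
Also $P(2x)\leq P(x)^2$ for $x\geq0$.
Summing over even $d\geq2$, we obtain
\begin{gather*}
\sum_dq_d\frac{(n+1)^d}{d!}=\frac{P(n+1)+P(-n-1)}2-1<b,\\
\sum_dq_d\frac{(2n+2)^d}{d!}\leq P(2n+2)<4b^2.
\end{gather*}
Since $H^1(T_{\bP^n})=0$, formula \eqref{eq:RR} and Lemmas~\ref{lem:vanishing} and \ref{lem:chA} give
\[
h^0(\sA)\geq r^2-2br-4b^2.
\]
\end{step}

\begin{step}
Let $\Gamma$ be a general line.
Twist $\sE$ so that $\sE|_\Gamma\simeq\bigoplus_i\cO(e_i)$ with $\min_ie_i=0$.
By Lemma~\ref{lem:twist} there is $\delta>0$ with $\sum_i(e_i+\delta)=n+1$.
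Thus $\sum_ie_i\leq n$.

The sheaf $\sG|_\Gamma$ is globally generated and is contained in $\bigoplus_{i,j}\cO(e_i-e_j)$.
Hence $\sG|_\Gamma\simeq\bigoplus_{l=1}^g\cO(a_l)$ with
\[
0\leq a_l\leq n,\qquad\sum_la_l\leq\sum_{i,j}\max(e_i-e_j,0)\leq rn.
\]
Apply Lemma~\ref{lem:restriction} with $A$ a hyperplane.
The summand $\cO(a_l)$ contributes the number of monomials of degree $a_l$ in $n+1$ variables, which is $P(a_l)$.
By convexity, $P(a)\leq1+a(b-1)/n$ for $0\leq a\leq n$.
Therefore
\[
h^0(\sA)\leq\sum_{l=1}^gP(a_l)\leq g+br.
\]
\end{step}

\begin{step}
Let $k$ be as in Proposition~\ref{prop:block}.
The two bounds imply
\[
r-k\leq6b+\frac{8b^2}r\leq7b.
\]
Thus $k\geq b\geq n+1$, and Proposition~\ref{prop:nef} applies.\qedhere
\end{step}
\end{proof}

\subsection{Rank of the nontrivial part}

\begin{proposition}\label{prop:Pnrank}
Let $\sE_0$ be a nef bundle on $\bP^n$ with $c\coloneqq c_1(\sE_0)\leq n$ and without a trivial summand.
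Then $\rank\sE_0\leq P(c)-1$.
\end{proposition}

\begin{proof}
Set $\rho\coloneqq\rank\sE_0$.
The cases $\rho\leq1$ are clear, so let $\rho\geq2$.

\setcounter{step}{0}
\begin{step}
We show $H^0(\sE_0^*)=0$, by the argument in \cite[Proof of Proposition~4.3]{Kan19}.
Suppose that there is a nonzero map $\sE_0\to\cO$.
It is surjective, since otherwise $\sE_0$ would have a quotient of negative degree on a general line through a zero of the map.

Its kernel $\sE'$ is nef.
Indeed, a quotient line bundle of negative degree of the pullback of $\sE'$ to a curve would give a rank two quotient of negative degree of the pullback of $\sE_0$.
By Proposition~\ref{prop:nef}, $\bP(\sE')$ is Fano.
Kodaira vanishing for its nef divisor $\xi$ gives $H^1(\sE')=0$.
Hence $\sE_0\simeq\sE'\oplus\cO$, contrary to the hypothesis.
\end{step}

\begin{step}
On $W\coloneqq\bP(\sE_0)$, the divisor $-K_W-\xi=(\rho-1)\xi+(n+1-c)\pi^*H$ is ample.
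By the Akizuki--Nakano theorem, $H^i(T_W(-\xi))=0$ for $i\geq2$.
The sheaves $\cO(-\xi)$ and $\pi^*T_{\bP^n}(-\xi)$ have no cohomology.
Thus the relative Euler and tangent sequences give
\[
H^i(\sE_0^*)\simeq H^i(T_\pi(-\xi))\simeq H^i(T_W(-\xi))=0\qquad(i\geq2).
\]
\end{step}

\begin{step}
It follows that $\chi(\sE_0^*)\leq0$.
Lemma~\ref{lem:chern}, applied on linear subspaces, gives $|p_d(\sE_0)|\leq c^d$.
By Riemann--Roch,
\[
\rho\leq\rho-\chi(\sE_0^*)=\sum_{d\geq1}(-1)^{d-1}q_d\frac{p_d(\sE_0)}{d!}\leq P(c)-1.\qedhere
\]
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pn}]
Take the nef twist given by Proposition~\ref{prop:Pnnef} and remove a maximal trivial summand.
By Proposition~\ref{prop:Pnrank}, the remaining bundle has rank at most $b-1$.

For sharpness, use all monomials of degree $n$ to define $\sQ$ by
\[
0\to\cO(-n)\to\cO^{\oplus b}\to\sQ\to0.
\]
Then $\sQ$ is globally generated of rank $b-1$ with $c_1(\sQ)=n$.
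Hence $\sQ\oplus\cO^{\oplus k}$ is Fano for all $k$.
An endomorphism of $\sQ$ lifts to a constant endomorphism of $\cO^{\oplus b}=H^0(\sQ)\otimes\cO$ which preserves $\cO(-n)$.
It acts on $\cO(-n)$ by a scalar.
The fibers of $\cO(-n)$ span $\bC^b$, so the endomorphism is itself a scalar.
Therefore $\sQ$ is indecomposable.
\end{proof}

\section{Applications}\label{sect:app}

It remains to deduce Corollaries~\ref{cor:family} and \ref{cor:Kss}.
We write $N\coloneqq N(n)$.

\subsection{Finiteness of the series}

\begin{proof}[Proof of Corollary~\ref{cor:family}]
Consider the pairs $(X,\sE)$ where $X$ is a Fano $n$-fold, $\sE$ is a nef bundle of rank $N$ and $-K_X-c_1(\sE)$ is ample.
By Theorem~\ref{thm:main} and Proposition~\ref{prop:nef}, it suffices to find a family of finite type consisting exactly of these pairs.

Let $A=-mK_X$ be as in Lemma~\ref{lem:constants}.
Kodaira vanishing on the Fano manifold $\bP(\sE)$ gives $H^i(\sE(jA))=0$ for $i>0$ and $j\geq0$.
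Hence $\sE$ is $n$-regular with respect to $A$, and its Hilbert polynomial is determined by the integers $h^0(\sE(jA))$ for $0\leq j\leq n$.

These integers are bounded in terms of $n$.
Indeed, on the curve $\Gamma$ of Lemma~\ref{lem:restriction}, the bundle $\sE|_\Gamma$ is nef of degree less than $A\cdot\Gamma\leq v$.
Thus $h^0(\sE|_\Gamma(lA))$ vanishes for $l<0$.
For $l\geq0$ it is at most $N+v+Nlv$, by Lemma~\ref{lem:curve}.
Lemma~\ref{lem:restriction} now gives the bound.

So only finitely many Hilbert polynomials occur, and $\sE$ is a quotient of a sum of boundedly many copies of $\cO_X(-nA)$.
Therefore all our pairs appear in finitely many relative Quot schemes over a finite type family containing all Fano $n$-folds.
Let $T$ be the open subset over which the universal quotient $\sU$ is locally free of rank $N$ and $\bP(\sU_t\oplus\cO^{\oplus n+1})$ is Fano.
By Proposition~\ref{prop:nef}, its points give exactly the required pairs.
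\end{proof}

\subsection{K-semistability}

For a prime divisor $E$ over a Fano manifold $Y$, let $A_Y(E)$ be its log discrepancy and
\[
S(E)\coloneqq\frac1{\vol(-K_Y)}\int_0^\infty\vol(-K_Y-tE)\,dt.
\]
Equivalently, $S(E)$ is the limit, as $l\to\infty$, of $1/l$ times the average vanishing order along $E$ of a basis of $H^0(-lK_Y)$ adapted to the filtration by vanishing order.
If $Y$ is K-semistable, then $S(E)\leq A_Y(E)$ for every $E$ \cite{Fuj19,Li17}.

\begin{proof}[Proof of Corollary~\ref{cor:Kss}]
By Theorem~\ref{thm:main}, $Y=\bP(\sE)$, where $\sE=\sE'\oplus\cO_X$ is nef and $M\coloneqq-K_X-c_1(\sE)$ is ample.
Let $D\coloneqq\bP(\sE')\in|\xi|$.
Let $E$ be the exceptional divisor of the blow-up of the section $\bP(\cO_X)\subset Y$.
Then $A_Y(D)=1$ and $A_Y(E)=r-1$.

The decomposition
\[
H^0(Y,-lK_Y)=\bigoplus_{j=0}^{rl}H^0\bigl(X,\Sym^j\sE'\otimes\cO_X(lM)\bigr)
\]
splits both filtrations.
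A nonzero element of the $j$-th summand has order $j$ along $E$ and order $rl-j$ along $D$.
Hence $S(D)+S(E)=r=A_Y(D)+A_Y(E)$, and K-semistability forces $S(D)=1$.

For $u\geq0$ the divisor $u\xi+\pi^*M$ is nef, with volume
\[
\sum_{i=0}^n\alpha_iu^{r-1+i},\qquad
\alpha_i\coloneqq\binom{n+r-1}{n-i}\,\xi^{r-1+i}\cdot(\pi^*M)^{n-i}\geq0.
\]
For $u<0$ its volume is zero.
Since $-K_Y-tD=(r-t)\xi+\pi^*M$, we get
\[
S(D)=\frac{\sum_i\frac r{r+i}\,\alpha_ir^{r-1+i}}{\sum_i\alpha_ir^{r-1+i}}.
\]
Thus $S(D)=1$ implies $\alpha_1=0$, that is, $c_1(\sE)\cdot M^{n-1}=0$.

The nef class $c_1(\sE)$ is therefore numerically trivial, and $\sE$ is numerically flat.
By \cite[Theorem~1.18]{DPS94}, $\sE$ is an iterated extension of unitary flat bundles.
The Fano manifold $X$ is simply connected and satisfies $H^1(\cO_X)=0$, so $\sE$ is trivial.

Every other $Y$ has $r<N$.
Its dimension is then bounded in terms of $n$, and the last assertion follows from \cite{KMM92}.
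\end{proof}

\end{document}
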